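\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\Xout}{X_{\mathrm{out}}}

\title{Maximal Nonuniqueness for the 2D Incompressible Euler Equation with Unbounded Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine how many solutions of the unforced planar Euler equation can start from one compactly supported vorticity in $\bigcap_{1\le p<\infty}L^p$. For every $\beta>1$ there is such a datum for which the velocities reached at each time $0<t\le1$ include $\exp(\eps^{-2}|\log\eps|^{-\beta})$ fields at mutual uniform distance at least $\eps$, for all small $\eps$. No datum has this property for $\beta<1$. The solutions of our datum form a set of infinite topological dimension. They come from infinitely many cascades of vortex octagons whose outcomes can be prescribed independently.
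\end{abstract}

\tableofcontents

\section{Introduction}
The vorticity $\omega$ and velocity $u$ of an ideal planar fluid satisfy
\[ \partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}. \]
Let $\mathcal X$ be the class of compactly supported functions of mean zero that lie in $L^p(\mathbb R^2)$ for every finite $p$. Choi~\cite{Choi} found a datum in $\mathcal X$ with two solutions. This paper determines how large the set of solutions of a single datum in $\mathcal X$ can be.

A \emph{solution} is a distributional solution belonging to $C([0,\infty);L^p)$ for all $1\le p<\infty$. By DiPerna and Lions~\cite{DL}, it is renormalized, is transported by a measure-preserving flow, and conserves its $L^p$ norms. For data in $\mathcal X$, the velocity is therefore bounded, the support stays compact, and $u\in C([0,\infty);L^2)$. This is the solution class of~\cite{Choi}.

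\paragraph*{Uniqueness and its failure.}
Yudovich~\cite{Y63,Y95} proved uniqueness for bounded vorticity and for vorticity whose $L^p$ norms grow very slowly. Vishik~\cite{Vishik} obtained nonuniqueness in $L^p$ in the presence of a force. The force was removed in several recent works. Choi~\cite{Choi} and, independently, Hou, Qin, Song and Zhang~\cite{HQSZ1} used a cascade of four-vortex configurations. Coiculescu~\cite{Coiculescu} used a radial datum made of concentric unstable rings. Hou, Qin, Song and Zhang~\cite{HQSZ2} found the exact growth of the $L^p$ norms at which stationary arrays of neutral vortices lose uniqueness. The manuscript~\cite{Hexagon} announces two distinct vanishing-viscosity limits. In the opposite direction, Galeati~\cite{Galeati} proved well-posedness for Baire generic finite-energy data on the torus.

\paragraph*{Counting solutions.}
Each of these unforced nonuniqueness theorems exhibits two solutions. When the datum is stationary, delaying the departure gives a one-parameter family. Convex integration produces very large families of weak solutions~\cite{DS}, but it has reached $L^p$ vorticity only for $p$ close to $1$~\cite{BCK}. To our knowledge, no infinite-dimensional family was known for a datum in $\mathcal X$.

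The solutions of one datum form a compact set, so a natural measure of their number is the $\eps$-entropy of Kolmogorov and Tikhomirov~\cite{KT}. For conservation laws it has been used to measure the states reached from a whole ball of data~\cite{DG,AGN}. Here it measures the information that must be supplied, in addition to the exact datum, to specify the velocity within $\eps$. For comparison, the velocities of \emph{all} vorticities in the unit ball of $L^p$ of a disk, $p>2$, have entropy of order $\eps^{-2}$~\cite{BS}. We show that one datum can come arbitrarily close to this order.

\paragraph*{Vortex polygons and concentrated vorticity.}
Our cascade passes an instability from small scales to large ones, as in~\cite{Choi,HQSZ1}, and is concentric, as in~\cite{Coiculescu,Hexagon}. Its building block is the regular octagon of point vortices, whose spectrum was computed by Havelock~\cite{Havelock}. The coupling between scales is a Laplace transform along an unstable orbit, which is nonzero when the two time scales are close. This device appears in~\cite{HQSZ2}. We confine positive vorticity by the moment method of Marchioro and Pulvirenti~\cite{MP} and Iftimie, Sideris and Gamblin~\cite{ISG}. The cutoff field in Lemma~\ref{lem:geometry} and the compactness lemma are adapted from~\cite{Choi}. The upper bound uses the flow estimate of Crippa and De Lellis~\cite{CDL}.

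\paragraph*{Main theorem.}
For $\omega_0\in\mathcal X$, let $\mathcal R_t$ be the set of velocities $u(t)$ of all solutions with datum $\omega_0$. Let $\mathcal H_t(\eps)$ be the natural logarithm of the least number of $L^\infty(\mathbb R^2)$ balls of radius $\eps$ that cover $\mathcal R_t$.

\begin{theorem}\label{thm:main}
Let $h:(0,1)\to[0,\infty)$ be nonincreasing, with $\int_0^1\eps h(\eps)\,d\eps<\infty$. There exists $\omega_0\in\mathcal X$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every $0<t\le1$, we have $\mathcal H_t(\eps)\ge h(\eps)$ for all sufficiently small $\eps$.
\item For every $T>0$, the velocities of the solutions with datum $\omega_0$ form a subset of $C([0,T];L^2)$ of infinite covering dimension.
\end{enumerate}
If $\int_0^1\sqrt{h(\eps)}\,d\eps<\infty$, the datum can instead be chosen so that (ii) holds and (i) holds with $L^2$ balls in place of $L^\infty$ balls.
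\end{theorem}

\begin{theorem}\label{thm:upper}
For every $\omega_0\in\mathcal X$, $t>0$ and $\gamma>0$,
\[ \lim_{\eps\to0}\eps^2\mathcal H_t(\eps)=0,\qquad \int_0^{1/2}\frac{\eps\,\mathcal H_t(\eps)}{|\log\eps|^\gamma}\,d\eps<\infty. \]
Both statements also hold with $L^2$ balls.
\end{theorem}

\begin{remark}
The bound $o(\eps^{-2})$ is optimal in both norms. Given a positive $g(\eps)=o(\eps^{-2})$, choose $\eps_k\downarrow0$ with $\eps_k^2g(\eps_k)\le8^{-k}$ and put $h=\sum_kkg(\eps_k)\mathbf 1_{(0,\eps_k]}$. Then $\limsup\mathcal H_t/g=\infty$.

In the uniform norm, the bound $\mathcal H_t(\eps)\ge\eps^{-2}|\log\eps|^{-\beta}$ for all small $\eps$ is attained for every $\beta>1$ and for no $\beta<1$. We do not decide $\beta=1$. In the energy norm we attain every $\beta>2$ and leave $1\le\beta\le2$ open. We do not optimize the growth of $\|\omega_0\|_{L^p}$, which is much faster than in~\cite{Choi,HQSZ2}.
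\end{remark}

\subsection{The octagon cascade}
Superposing known examples does not evidently give independent choices. Their data are tuned to unstable states at every scale, and each copy disturbs the others. We therefore need a cascade that works in every sufficiently weak external strain, with a datum that does not depend on the strain.

Ring $n$ of our cascade consists of eight small positive vortices on a circle of radius $r_n$, rotating with frequency of order $B^n$. Its most unstable deformation is the fourth Fourier mode. Everything inside the ring is a cluster of positive vorticity, which stays confined whatever its internal motion. When ring $n+1$ deforms, the fourth moment of this cluster seeds the instability of ring $n$. We attach to each ring a number $y_n$, the coefficient of its growing mode, and prove
\[ y_{n+1}=\pm1\quad\Longrightarrow\quad\pm y_n>1. \]
Consequently an arbitrarily deep perturbation can give $y_0$ any value in $(-1,1)$. The implication is a strict inequality at the two ends of an interval, so the Poincar\'e--Miranda theorem prescribes $y_0$ in many interacting cascades at once.

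\subsection{Arrays and the exponent two}
Place $S^2$ neutralized cascades on a square lattice of spacing $d$. Each one stores a sign, and changing the sign changes the nearby velocity by an amount comparable to $d$. This gives entropy of order $S^2$ at resolution $\eps\asymp d$, at the cost of area $S^2d^2$. One array for each dyadic $\eps$, with $S^2\asymp h(\eps)$, requires total area comparable to $\int\eps h(\eps)\,d\eps$.

Section~\ref{sec:octagon} treats the point-vortex octagon and Section~\ref{sec:confinement} the confinement of positive vorticity. Section~\ref{sec:cascade} analyzes one cascade in an external field. Section~\ref{sec:arrays} couples the cascades and counts their outcomes. Sections~\ref{sec:limit} and~\ref{sec:upper} prove Theorems~\ref{thm:main} and~\ref{thm:upper}.

\section{Octagon dynamics and the transfer coefficient}\label{sec:octagon}

We compute the spectrum of the octagon, follow its most unstable direction, and integrate the fourth moment along this trajectory.

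\subsection{Equations and linearization}
Identify $\mathbb R^2$ with $\mathbb C$. A vortex of circulation $2\pi$ at the origin has conjugate velocity $-i/z$. Take eight such vortices and a ninth of circulation $2\pi\mu$, where $0\le\mu\le1/100$. The positions $w_j$, $j\in\mathbb Z/8\mathbb Z$, of the eight relative to the ninth satisfy
\begin{equation}\label{eq:points}
\dot{\bar w}_j=-i\Big(\sum_{l\ne j}\frac1{w_j-w_l}+\frac\mu{w_j}+\sum_l\frac1{w_l}\Big).
\end{equation}
Put $\zeta=e^{i\pi/4}$, $\sigma=7/2+\mu$, and $w_j=e^{i\sigma\tau}\zeta^j(1+x_j)$, where $\tau$ is time. Then \eqref{eq:points} becomes the autonomous system $\dot x=V_\mu(x)$ given by
\begin{equation}\label{eq:shape}
\dot{\bar x}_j=i\sigma(1+\bar x_j)-\sum_{d=1}^7\frac i{1-\zeta^d+x_j-\zeta^dx_{j+d}}-\frac{i\mu}{1+x_j}-\sum_l\frac{i\zeta^{j-l}}{1+x_l}.
\end{equation}
The rotating octagon is the equilibrium $x=0$. Let $L_\mu=DV_\mu(0)$ and $|x|=\max_j|x_j|$. Write $x_j=\sum_m\xi_m\zeta^{mj}$ and call $\xi_m$ the mode $m$, with $m$ taken modulo $8$. Define
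\[ \lambda=\sqrt{8-16\mu},\qquad v_j=(-1)^j\Big(1+\frac{i\lambda}8\Big),\qquad q(x)=\frac12\re\xi_4+\frac4\lambda\im\xi_4,\qquad\kappa=\frac4\lambda-\frac i2. \]
Then $q(v)=1$, and $q$ takes the value $\re(\kappa\psi)$ on the vector $(i\bar\psi(-1)^j)_j$. Let $\mathcal M_3$ be the span of the modes $\pm3$, and let $\mathcal M_0=\{\xi_3=\xi_{-3}=0,\ q=0\}$.

\begin{lemma}\label{lem:spectrum}
The decomposition $\mathbb C^8=\mathbb Rv\oplus\mathcal M_3\oplus\mathcal M_0$ is invariant under $L_\mu$, and $L_\mu v=\lambda v$. For $\tau\ge0$, uniformly in $\mu$,
\[ \|e^{\tau L_\mu}|_{\mathcal M_3}\|\le Ce^{0.7\lambda\tau},\qquad\|e^{\tau L_\mu}|_{\mathcal M_0}\|\le C(1+\tau). \]
\end{lemma}

\begin{proof}
The sum $\sum_{d=1}^7\zeta^{dr}/(1-\zeta^d)$ equals $7/2$ for $r=0$ and $r-9/2$ for $1\le r\le7$. Adding these values for $0\le r\le m\le7$ gives
\[ \sum_{d=1}^7\frac{1-\zeta^{d(m+1)}}{(1-\zeta^d)^2}=\frac72-\frac{m(8-m)}2. \]
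Hence the linearization of \eqref{eq:shape} is
\[ \dot\xi_m=-i\sigma\xi_m-ib_{-m}\bar\xi_{-m},\qquad b_m=\sigma-\frac{m(8-m)}2+8\delta_{m1}\quad(0\le m\le7). \]
On the modes $\pm m$, the operator $L_\mu^2$ is multiplication by $b_mb_{-m}-\sigma^2$. For $m=0,1,2,3,4$ this number is
\[ 0,\qquad\mu-\tfrac{49}4,\qquad-6-12\mu,\qquad\tfrac{15}4-15\mu,\qquad8-16\mu. \]
The ratio of the last two is at most $15/32<0.7^2$. In mode $4$ the equations are $\re\dot\xi_4=8\im\xi_4$ and $\im\dot\xi_4=(1-2\mu)\re\xi_4$. Thus $L_\mu v=\lambda v$ and $q\circ L_\mu=\lambda q$, and the other eigenvalue in this mode is $-\lambda$.
\end{proof}

\subsection{The unstable trajectory}
In this subsection $\mu=0$. Call $x$ \emph{collision-free} if the points $\zeta^j(1+x_j)$ are distinct and nonzero. Their centered moments are
\[ \Sigma_m(x)=\sum_j\Big(\zeta^j(1+x_j)-\frac18\sum_l\zeta^l(1+x_l)\Big)^m. \]
We have $\Sigma_2(0)=0$ and $\Sigma_4(x)=32\xi_4+O(|x|^2)$.

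\begin{lemma}\label{lem:orbit}
For each sign there is a unique solution of $\dot x=V_0(x)$ with
\[ \Xi^\pm(\tau)=\pm e^{\lambda\tau}v+O(e^{6\lambda\tau/5})\qquad(\tau\to-\infty). \]
It exists for all $\tau$ and stays in a compact collision-free subset of $\{\max_j|1+x_j|\le3\}$. Moreover $\Sigma_4(\Xi^-)=-\Sigma_4(\Xi^+)$, and
\[ Y(\beta)=\int_{\mathbb R}e^{-\beta(\lambda+14i)\tau}e^{14i\tau}\,\Sigma_4(\Xi^+(\tau))\,d\tau \]
has only isolated zeros in $0<\beta<1$.
\end{lemma}

\begin{proof}
Since $\|e^{\tau L_0}\|\le Ce^{\lambda\tau}$ for $\tau\ge0$, the stated solutions are the fixed points of
\[ x\mapsto\pm e^{\lambda\tau}v+\int_{-\infty}^\tau e^{(\tau-\tau')L_0}(V_0-L_0)(x(\tau'))\,d\tau'. \]
For very negative $\tau_0$, this map is a contraction on any given large ball of the norm $\sup_{\tau\le\tau_0}e^{-\lambda\tau}|x(\tau)|$. This proves local existence and uniqueness.

The shift $x_j\mapsto x_{j+1}$ is a symmetry of \eqref{eq:shape} which reverses the signs of $v$ and $\Sigma_4$. By uniqueness it exchanges $\Xi^+$ and $\Xi^-$. In particular $w_{j+4}=-w_j$, so the last sum in \eqref{eq:points} vanishes. We are left with eight equal vortices, which conserve $\sum|w_j|^2=8$ and $\sum_{j<l}\log|w_j-w_l|$. Their mutual distances are therefore bounded below, and so is $|w_j|=|w_j-w_{j+4}|/2$.

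The function $\Sigma_4(\Xi^+)$ is bounded, and equals $32(1+i\lambda/8)e^{\lambda\tau}+O(e^{6\lambda\tau/5})$ for $\tau\le0$. Hence $Y$ is real analytic on $(0,1)$, and
\[ Y(\beta)=\frac{32(1+i\lambda/8)}{(1-\beta)(\lambda+14i)}+O(1)\qquad(\beta\uparrow1). \]
It is therefore not identically zero.
\end{proof}

\section{Confinement of positive vorticity}\label{sec:confinement}

The following lemma applies both to an individual vortex core and to a whole cluster of smaller rings. It makes no assumption on the internal motion. We use the elementary bound
\begin{equation}\label{eq:speed}
\big\||K|*|f|\big\|_{L^\infty}\le C\|f\|_{L^1}^{1/3}\|f\|_{L^4}^{2/3}.
\end{equation}

\begin{lemma}\label{lem:confine}
Let $\nu(t)\ge0$, $0\le t\le T$, be bounded and compactly supported, with $1\le\int\nu\le100$ and centroid $c(t)$. Suppose that $\nu$ is transported by the measure-preserving flow of $K*\nu+F$, where $F(t,\cdot)$ is $\Lambda(t)$-Lipschitz on $\supp\nu(t)$. Let $\supp\nu(0)$ lie within distance $a\le10$ of $c(0)$, and put
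\[ Q=\exp\Big(2\int_0^T\Lambda\Big),\qquad\ell=Q^2a^{1/2}(1+T)^{1/4}. \]
For every even $m\ge4$,
\[ \int|x-c(t)|^m\nu(t,x)\,dx\le C_m\ell^m. \]
If also $H\ge1$ and $T\|\nu\|_{L^4}^{2/3}H^{-m/3}\le a^{1/2}$, then $\supp\nu(t)$ lies within distance $C_mQH\ell$ of $c(t)$.
\end{lemma}

\begin{proof}
Use coordinates centered at $c(t)$, and let $N_m^m$ be the $\nu$-average of $|x|^m$. The centroid moves with the average of $F$, so $|F(x)-\dot c|\le\Lambda(|x|+N_2)$ on the support. The field $F$ thus contributes at most $2\Lambda N_m$ to $\dot N_m$. By symmetrization, the self-induced contribution to the derivative of $N_m^m$ is a bounded multiple of the double integral of
\[ k_m(x,y)=\frac{x^\perp\cdot y}{|x-y|^2}\big(|x|^{m-2}-|y|^{m-2}\big) \]
against $\nu\otimes\nu$. Since $k_2=0$, we get $N_2\le Qa$.

The inequality $|x^\perp\cdot y|\le\min\{|x|,|y|\}|x-y|$ gives $|k_4|\le|x|^2+|y|^2$. For $m\ge6$, subtract from $k_m$ the function $x^\perp\cdot y\,(|x|^{m-4}-|y|^{m-4})$, whose double integral vanishes because the centroid is zero. For $|y|\le|x|$ the difference is $O(|y|^2|x|^{m-4})$. This follows by expansion in $|y|/|x|$ when $|y|\le|x|/2$, and otherwise because both terms are $O(|x|^{m-2})$. Consequently, for all even $m\ge4$,
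\[ \frac d{dt}N_m^4\le C_mQ^2a^2+8\Lambda N_m^4, \]
and Gronwall's inequality gives $N_m\le C_m\ell$.

The self-induced radial velocity at $x$ is
\[ \frac1{2\pi|x|}\int x^\perp\cdot y\,\Big(\frac1{|x-y|^2}-\frac1{|x|^2}\Big)\nu(y)\,dy. \]
Split the integral at $|y|=|x|/2$. For $|x|\ge H\ell$, the mass in $|y|>|x|/2$ is at most $C_mH^{-m}$. By \eqref{eq:speed}, the radial velocity is therefore at most
\[ CN_2^2|x|^{-3}+C_m\|\nu\|_{L^4}^{2/3}H^{-m/3}\le C_m\ell/T. \]
The distance $\rho$ of a particle from the centroid thus satisfies $\dot\rho\le C_m\ell/T+\Lambda(\rho+Qa)$ whenever $\rho\ge H\ell$. Since $Qa\le4\ell$, Gronwall's inequality gives the support bound.
\end{proof}

\section{One cascade in an external field}\label{sec:cascade}

We build the cascade and show that its outcome can be prescribed in every weak external strain. Each ring is analyzed from time zero, using only confinement for the vorticity inside it.

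\subsection{Scales and initial data}
The letter $C_0$ denotes absolute constants. The proof of Lemma~\ref{lem:reduction} fixes an absolute integer $P>10$ and an absolute lower bound for $B$. By Lemma~\ref{lem:orbit}, we can choose $B\ge10^4$ above this bound with $Y(1/B)\ne0$. Define $\eta>0$ and $\vartheta\in\mathbb R$ by
\begin{equation}\label{eq:normalization}
\kappa e^{4i\vartheta}Y(1/B)=2\eta,
\end{equation}
with $\kappa$ taken at $\mu=0$. The large parameter $R_0$ is chosen last. In this section, constants $C$ may depend on $P$ and $B$, but not on $R_0$, the ring, or the solution considered.

For $n\ge0$ put
\[ R_n=R_0+n,\qquad r_0=1,\qquad r_{n+1}=\frac{r_n}{R_n},\qquad\Omega_n=B^n,\qquad\mu_n=8\sum_{k>n}\frac{\Omega_kr_k^2}{\Omega_nr_n^2}\le\frac{16B}{R_n^2}. \]
Write $\sigma_n,\lambda_n,v_n,q_n,\kappa_n$ for the quantities of Section~\ref{sec:octagon} at $\mu=\mu_n$. Define
\[ t_n=\sum_{k\ge n}\frac{\log(R_k^6/\eta)}{\lambda_k\Omega_k},\qquad E_n(t)=e^{\lambda_n\Omega_n(t-t_n)},\qquad\phi_n(t)=\theta_n+\sigma_n\Omega_nt. \]
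Here $\theta_0=0$, and the other initial phases are determined by $\phi_{n+1}(t_{n+1})-\phi_n(t_{n+1})=\vartheta$. By definition $E_n(t_{n+1})=\eta R_n^{-6}$. Since $R_{n+1}\le2R_n$ and $B\ge10^4$, for large $R_0$ we have
\begin{equation}\label{eq:times}
\lambda_n\Omega_nt_{n+1}\le\tfrac1{200}\log R_n,\qquad R_n^{-6.01}\le E_n(0)\le R_n^{-5.99},\qquad\Omega_nt_n\le3\log R_n,
\end{equation}
and
\begin{equation}\label{eq:sum}
\sum_{h\le k}\Omega_hR_h^{-\gamma}\le2\Omega_kR_k^{-\gamma}\qquad(0\le\gamma\le10).
\end{equation}

Fix a radial $\varphi\in C_c^\infty(B(0,1))$ with $\varphi\ge0$, $\varphi(0)>0$ and $\int\varphi=1$. \emph{Ring $n$} consists of eight \emph{cores} centered at $r_ne^{i\theta_n}\zeta^j$. Each is a rescaled copy of $\varphi$ with radius $R_n^{-P}r_n$ and integral $2\pi\Omega_nr_n^2$. Let $W$ be the sum of all rings. Ring $n$ has $L^p$ norm at most $C\Omega_nR_n^{2P}r_n^{2/p}$, and $r_n\le1/n!$. Hence $W$ lies in every finite $L^p$.

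For $N\ge1$ and $s\in[-1,1]$, define a bounded approximation $W^{N,s}$ by two changes. Replace the rings beyond $N$ by one copy of $\varphi$ centered at $0$, with radius $r_{N+1}$ and the same total integral. Move the centers of ring $N$ to
\[ r_Ne^{i\theta_N}\zeta^j\big(1+sR_N^{1/10}E_N(0)v_{N,j}\big). \]
The centroid of ring $N$ remains $0$. As $N\to\infty$, $W^{N,s}\to W$ in every finite $L^p$, uniformly in $s$.

A \emph{driven cascade} is a function $\omega(t)$, $0\le t\le2t_0$, obtained by transporting some $W^{N,s}$ along the flow of $K*\omega+F$. Here $F$ is any continuous, divergence-free field, log-Lipschitz in space, such that
\begin{equation}\label{eq:driven}
|F(t,z)-F(t,z')|\le R_0^{-10}|z-z'|\qquad\text{for }z,z'\in\supp\omega(t).
\end{equation}
For $n\le N$, let $z_{n,j}(t)$ be the centroids of the transported cores of ring $n$. Let $\nu_n(t)$ be the transported part of $W^{N,s}$ inside ring $n$, and let $c_n(t)$ be its centroid. Define the shape $x_n(t)\in\mathbb C^8$ and the normalized moments by
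\[ z_{n,j}-c_n=r_ne^{i\phi_n}\zeta^j(1+x_{n,j}),\qquad M_{n,m}=\frac1{2\pi\Omega_{n+1}r_{n+1}^{m+2}}\int(z-c_n)^m\nu_n. \]
Thus $x_n(0)=0$ for $n<N$. The \emph{units of ring $n$} are $r_n$ for length, $\Omega_n^{-1}$ for time, and $\Omega_n$ for vorticity. Summing the bounds for the individual rings shows that $\|\nu_n\|_{L^4}\le CR_n^{2P}$ in the units of ring $n+1$.

\subsection{The shape equation}
When one ring $n$ is under consideration, write
\[ R=R_n,\qquad E=E_n,\qquad\cE=E_n^{3/5}. \]
By \eqref{eq:times}, $\cE\ge R^{-3.61}$ for all $t\ge0$.

\begin{lemma}\label{lem:reduction}
Fix $C_*\ge1$ and a compact collision-free set $\mathcal K\subset\{\max_j|1+x_j|\le4\}$, and let $R_0$ be sufficiently large. Suppose that a driven cascade satisfies, for some $n\le N$,
\[ x_n\in\mathcal K,\qquad|x_n|\le C_*\cE,\qquad E\le C_*\qquad\text{on }[0,T]. \]
Then the following hold on $[0,T]$, with constants that may depend on $C_*$ and $\mathcal K$.
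\begin{enumerate}[label=(\roman*)]
\item Each core of ring $k\le n$ lies within $R_k^{-10}r_k$ of its centroid, and $\nu_n$ lies within $R^{1/100}r_{n+1}$ of $c_n$. The velocity not induced by $\nu_n$ is $\Lambda_n(t)$-Lipschitz on $\supp\nu_n$, with $\int_0^T\Lambda_n\le C$.
\item If $n\ge1$, then $M_{n-1,4}=e^{4i\phi_n}\Sigma_4(x_n)+O(R^{-1})$.
\item Put $\psi_n=BR^{-6}e^{-4i\phi_n}M_{n,4}$. Then $|\psi_n|\le CR^{-5.96}$ and
\[ \Omega_n^{-1}\dot x_n=V_{\mu_n}(x_n)+g^{(0)}+g^{(3)}+\big(i\bar\psi_n(-1)^j\big)_j+O(R^{-3}\cE+R^{-1}\cE^2), \]
where $g^{(0)}\in\mathcal M_0$, $g^{(3)}\in\mathcal M_3$, $|g^{(0)}|\le CR^{-1/3}\cE$, and $|g^{(3)}|\le CR^{-1}\cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Xout=\max_{k<n}|x_k|$, with $\Xout=0$ if $n=0$. We work on the maximal initial interval on which the support bounds in (i) hold and $\Xout\le R^{-1}\cE$. All these inequalities are strict at $t=0$. Since $E\le C_*$, we have $T\le2t_n$. Hence $\Omega_kT\le6\log R_k$ for $k\le n$.

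\emph{Step 1. Inner moments.}
For $k<n$, the cluster $\nu_k$ consists of ring $k+1$ and $\nu_{k+1}$. Therefore
\begin{equation}\label{eq:centers}
c_k-c_{k+1}=\frac1{8+\mu_{k+1}}\sum_j(z_{k+1,j}-c_{k+1}),\qquad|c_k-c_{k+1}|\le r_{k+1}|x_{k+1}|,
\end{equation}
and $\nu_k$ lies within $10r_{k+1}$ of $c_k$. For every $k\le n$ it follows that $|M_{k,m}|\le CR_k^{m/100}$. The cores are small and $\mu_{k+1}\le CR_k^{-2}$, so
\begin{equation}\label{eq:moments}
M_{k,m}=e^{im\phi_{k+1}}\Sigma_m(x_{k+1})+O(R_k^{-2})\qquad(k<n,\ m=2,4).
\end{equation}
This gives (ii), and also $|M_{k,2}|\le C(|x_{k+1}|+R_k^{-2})$.

\emph{Step 2. Outer fields.}
For $h\le k\le n$, point vortices at the centroids of ring $h$ induce at $c_k+w$ the conjugate velocity
\begin{equation}\label{eq:taylor}
i\Omega_hr_h^2\sum_{m\ge0}w^m\sum_l(z_{h,l}-c_k)^{-m-1}.
\end{equation}
For $m\le6$, the inner sum vanishes on a regular octagon centered at $c_k$. By \eqref{eq:centers}, a ring $h<k$ is within $\Delta_kr_h$ of such an octagon, where
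\[ \Delta_k=2\Xout\quad(k<n),\qquad\Delta_n=2\Xout+2R^{-1}|x_n|\le CR^{-1}\cE. \]
Replacing the cores of ring $h$ by points changes the velocity by $C\Omega_hr_hR_h^{-10}$ and its gradient by $C\Omega_hR_h^{-10}$, at distances from them comparable to $r_h$. Use \eqref{eq:sum} to add these errors, and note that it also gives $R_0^{-10}\le2\Omega_kR_k^{-10}$. Differentiating \eqref{eq:taylor} on $|w|\le R_k^{-0.99}r_k$, we find that rings $0,\dots,k$ have there a Lipschitz constant at most
\begin{equation}\label{eq:lipschitz}
\Lambda_k=C\Omega_k\big(|x_k|+\Delta_k+R_k^{-5}\big).
\end{equation}
The same bound holds on $\supp\nu_k$ after adding $F$. In particular $\int_0^T\Lambda_n\le C$.

\emph{Step 3. Centroid equations.}
Each centroid moves with the average, over its own vorticity, of the velocity not induced by that vorticity. The point vortices of ring $k$ and the total circulation of $\nu_k$ give \eqref{eq:points}. Expand the rest of the field of $\nu_k$ in multipoles, and the outer fields by \eqref{eq:taylor}. We obtain $\Omega_k^{-1}\dot x_k=V_{\mu_k}(x_k)+g_k$, where
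\begin{equation}\label{eq:forcing}
\begin{aligned}
\bar g_{k,j}={}&-iB\sum_{m\ge2}R_k^{-m-2}M_{k,m}e^{-im\phi_k}\zeta^{-mj}(1+x_{k,j})^{-m-1}\\
&+\sum_{m\ge0}\alpha_{k,m}\zeta^{(m+1)j}(1+x_{k,j})^m+O(R_k^{-10}).
\end{aligned}
\end{equation}
The last term contains $F$, whose common value cancels, and the core errors. The term with $\alpha_{k,0}$ is the difference between the average of the ring fields over $\nu_k$ and their value at $c_k$. By \eqref{eq:taylor}, \eqref{eq:lipschitz}, and $r_k/r_h\le2/R_k$ for $h<k$,
\begin{gather*}
|\alpha_{k,0}|\le CR_k^{-0.99}\big(|x_k|+\Delta_k+R_k^{-5}\big),\\
|\alpha_{k,m}|\le C_0R_k^{1-m}\Delta_k\quad(1\le m\le6),\qquad|\alpha_{k,m}|\le C_0(4/R_k)^{m-1}\quad(m\ge7).
\end{gather*}

\emph{Step 4. Closing the bounds.}
For $k<n$, equations \eqref{eq:moments} and \eqref{eq:forcing} give
\[ |\dot x_k|\le\Omega_k\big(C_0\Xout+CR_k^{-4}|x_{k+1}|+CR_k^{-4.9}\big)\le\Omega_n\big(C_0B^{-1}+CR^{-1/5}\big)R^{-1}\cE. \]
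Here we used \eqref{eq:sum} and $\cE\ge R^{-3.61}$. Since $x_k(0)=0$ and $\int_0^t\Omega_n\cE\le\cE(t)$, the choice $B\ge4C_0$ improves the bound on $\Xout$ by a factor two.

The field acting on a core of ring $k$ has Lipschitz constant at most $C_0\Omega_k$ whenever $|x_k|\le1/10$. The only exception occurs for $k=n$, on an interval of length $C/\Omega_n$, where the constant is at most $C\Omega_n$. Apply Lemma~\ref{lem:confine} in the units of ring $k$, with
\[ a=R_k^{-P},\qquad Q\le CR_k^{12C_0},\qquad\|\nu\|_{L^4}\le CR_k^{2P},\qquad H=R_k,\qquad m=12P. \]
The core has radius at most $CR_k^{2+36C_0-P/2}r_k$. This improves the assumed bound if $P\ge72C_0+26$. Next apply the lemma to $\nu_n$ in the units of ring $n+1$, with $a=2$, $Q\le C$, $H=R^{1/200}$ and $m=1000P$. The elapsed time is at most $6B\log R$, so the radius is at most $CR^{1/200}(\log R)r_{n+1}$. All the assumed bounds are improved, and they hold on $[0,T]$.

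\emph{Step 5. Sorting the modes.}
Take $k=n$ in \eqref{eq:forcing}. Replacing every power of $1+x_{n,j}$ by $1$ costs $O(R^{-3}\cE+R^{-1}\cE^2)$. Each term of $g_n$ is then a single mode. The multipole $m=4$ is the displayed term with $\psi_n$. Up to constants, the others are bounded as follows.
\[ \begin{array}{c|c|c}
\text{term}&\text{mode}&\text{size}\\\hline
M_{n,2}&2&R^{-3.98}\le R^{-1/3}\cE\\
M_{n,3}&3&R^{-4.97}\le R^{-1}\cE\\
M_{n,m},\ m\ge5&\text{any}&R^{-6.95}\le R^{-3}\cE\\
\alpha_{n,0},\ \alpha_{n,1},\ \alpha_{n,7}&-1,\ -2,\ 0&R^{-0.99}\cE\\
\alpha_{n,2}&-3&R^{-2}\cE\\
\text{other }\alpha_{n,m}&\text{any}&R^{-3}\cE
\end{array} \]
This proves (iii).
\end{proof}

\subsection{Growth of one ring}
Define $t_n'$ by $E_n(t_n')=1/R_n$, and put
\[ y_n=R_n\,q_n\big(x_n(t_n')\big). \]

\begin{lemma}\label{lem:growth}
There is $\delta>0$ such that, for large $R_0$, every driven cascade satisfies the following for $n\le N$.
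\begin{enumerate}[label=(\roman*)]
\item We have $|x_n|\le\cE$ on $[0,t_n']$, and
\begin{equation}\label{eq:y}
y_n=\frac{q_n(x_n(0))}{E(0)}+\int_0^{t_n'}\frac{\Omega_n\re(\kappa_n\psi_n)}{E}\,dt+O(R^{-1/5}).
\end{equation}
The integral is $O(R^{1/20})$. In particular, $\pm y_N>1$ when $s=\pm1$.
\item If $|y_n|\le1$, then $|x_n|\le\cE$ as long as $E\le\delta$, and
\begin{equation}\label{eq:linear}
|x_n-y_nEv_n|\le C(R^{-1/5}\cE+\cE^2)\qquad\text{when }R^{-1}\le E\le\delta.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\delta^{3/5}\le1/10$. Work on the maximal initial interval where $E\le\delta$ and $|x_n|\le\cE$. There Lemma~\ref{lem:reduction} applies with $\mathcal K=\{|x|\le1/10\}$ and $C_*=1$, and $V_{\mu_n}(x_n)=L_{\mu_n}x_n+O(\cE^2)$.

The components of $x_n$ in $\mathcal M_0$ and $\mathcal M_3$ vanish initially. They are forced by $O(R^{-1/3}\cE+\cE^2)$ and $O(R^{-1}\cE+\cE^2)$, respectively. In the time $\Omega_nt$, the function $\cE$ grows at rate $0.6\lambda_n$. By Lemma~\ref{lem:spectrum} and Duhamel's formula, the first component is $O(R^{-1/3}\cE+\cE^2)$, and the second is at most
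\[ CR^{-1}\cE\,(E/E(0))^{1/10}+C\cE^2\le CR^{-0.399}\cE+C\cE^2. \]
Thus
\begin{equation}\label{eq:transverse}
x_n=q_n(x_n)v_n+O(R^{-1/3}\cE+\cE^2).
\end{equation}
The remaining component satisfies
\begin{equation}\label{eq:unstable}
\frac d{dt}\frac{q_n(x_n)}E=\frac{\Omega_n}E\big(\re(\kappa_n\psi_n)+O(R^{-3}\cE+\cE^2)\big).
\end{equation}
By \eqref{eq:times}, the error integrates to $O(R^{-3}E(0)^{-2/5}+E^{1/5})=O(R^{-1/2}+E^{1/5})$. The term with $\psi_n$ integrates to $O(R^{-5.96}/E(0))=O(R^{1/20})$. The initial value is $0$ for $n<N$ and $sR^{1/10}$ for $n=N$. Hence $|q_n(x_n)|\le CR^{1/10}E$. For $E\le1/R$, equation \eqref{eq:transverse} now improves the assumed bound to $|x_n|\le\cE/2$. This proves (i).

For (ii), integrate \eqref{eq:unstable} from $t_n'$. The term with $\psi_n$ now contributes $O(R^{-4})$, and $q_n(x_n)=y_nE+O(R^{-1/2}E+\cE^2)$. Together with \eqref{eq:transverse}, this gives \eqref{eq:linear}. If $|y_n|\le1$ and $\delta$ is small, \eqref{eq:linear} again implies $|x_n|\le\cE/2$.
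\end{proof}

\subsection{Transfer to the next ring}

\begin{lemma}\label{lem:transfer}
For large $R_0$, every driven cascade has the following property. If $n<N$ and $y_{n+1}=\pm1$, then $\pm y_n>1$.
\end{lemma}

\begin{proof}
Consider any sequence of driven cascades and indices $n$ with $R_0\to\infty$ and with $y_{n+1}$ equal to the same sign $\pm1$. It suffices to prove $y_n\to\pm2$. Use the time $\tau=\Omega_{n+1}(t-t_{n+1})$, so that $E_{n+1}=e^{\lambda_{n+1}\tau}$. Note that $\mu_n,\mu_{n+1}\to0$, and let $\lambda,\kappa$ denote the values at $\mu=0$.

\emph{The source ring.}
By Lemmas~\ref{lem:reduction}(iii) and~\ref{lem:growth}(ii), the functions $x_{n+1}$ are precompact for locally uniform convergence on $\{e^{\lambda\tau}<\delta\}$. Every limit solves $\dot x=V_0(x)$ and, by \eqref{eq:linear}, has the asymptotics of $\Xi^\pm$. Thus $x_{n+1}\to\Xi^\pm$ there.

Now fix any $\tau_*$. Let $\mathcal K$ be a compact collision-free neighborhood of the closure of the orbit $\Xi^\pm$, containing $\{|x|\le1/10\}$, and take $C_*$ large depending on $\tau_*$ and $\delta$. For $\tau\le\tau_*$, as long as $x_{n+1}\in\mathcal K$, Lemma~\ref{lem:reduction} shows that $x_{n+1}$ solves $\dot x=V_0(x)+o(1)$. Continuous dependence extends the convergence up to $\tau_*$. By Lemma~\ref{lem:reduction}(ii),
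\begin{equation}\label{eq:convergence}
e^{-4i\phi_{n+1}}M_{n,4}\longrightarrow\pm\Sigma_4(\Xi^+(\tau))\qquad\text{locally uniformly in }\tau\in\mathbb R.
\end{equation}

\emph{The receiving ring.}
We have $E_n=\eta R^{-6}e^{\lambda_n\tau/B}$ and $\phi_{n+1}-\phi_n=\vartheta+(\sigma_{n+1}-\sigma_n/B)\tau$. Since $x_n(0)=0$, formula \eqref{eq:y} becomes
\begin{equation}\label{eq:laplace}
y_n=\frac1\eta\re\Big(\kappa_ne^{4i\vartheta}\int e^{-(\lambda_n+4i\sigma_n)\tau/B}e^{4i\sigma_{n+1}\tau}\,e^{-4i\phi_{n+1}}M_{n,4}\,d\tau\Big)+o(1).
\end{equation}
The integral runs over the interval corresponding to $0\le t\le t_n'$, which exhausts $\mathbb R$.

Where $E_{n+1}\le\delta$, Lemmas~\ref{lem:reduction}(ii) and~\ref{lem:growth}(ii) give $|M_{n,4}|\le C(E_{n+1}^{3/5}+R^{-1})$. The first term is integrable against the weight $e^{-\lambda_n\tau/B}$. The second contributes $O(R^{-1+1/200})$, by \eqref{eq:times}.

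For $\tau\ge0$, apply Lemma~\ref{lem:confine} to $\nu_n$, starting at time $t_{n+1}$, in the units of ring $n+1$. At that time $x_{n+1}$ is close to $\Xi^\pm(0)$, so we may take $a=10$. Lemmas~\ref{lem:growth}(i) and~\ref{lem:reduction}(i) for ring $n$ give $Q\le C$ up to time $t_n'$. Hence $|M_{n,4}|\le C(1+\tau)$, which is also integrable against the weight.

We can therefore pass to the limit in \eqref{eq:laplace} using \eqref{eq:convergence}. Since $4\sigma=14$ at $\mu=0$, the integral tends to $\pm Y(1/B)$. By \eqref{eq:normalization}, $y_n\to\pm2$.
\end{proof}

\subsection{The outcome of a cascade}
Define the \emph{outcome} $Z\in[-1,1]$ of a driven cascade as follows. If $|y_n|<1$ for all $0\le n\le N$, put $Z=y_0$. Otherwise let $Z$ be the sign of $y_n$ at the largest $n$ with $|y_n|\ge1$.

\begin{proposition}\label{prop:outcome}
For large $R_0$, the following hold.
\begin{enumerate}[label=(\roman*)]
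\item Among driven cascades with a given $N$, the outcome is a continuous function of $(y_0,\dots,y_N)$. It equals $\pm1$ when $s=\pm1$, and equals $y_0$ when $|Z|<1$.
\item There are $\rho>0$ and a nondegenerate interval $J\subset[2t_0/3,t_0]$ with the following property. Let $\omega,\omega'$ be driven cascades with opposite outcomes $\pm1/2$, let $t\in J$, and let $w\in\mathbb C$. Then some disk $B(z,\rho)$ contains a core of ring $0$ of $\omega(t)$, while $B(z,2\rho)$ meets no core of ring $0$ of $\omega'(t,\cdot-w)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Continuity is clear if all $|y_n|<1$. Otherwise let $n$ be the largest index with $|y_n|\ge1$. If $|y_n|>1$, then $Z$ is locally constant. If $y_n=\pm1$ and $n\ge1$, then $\pm y_{n-1}>1$ by Lemma~\ref{lem:transfer}, and $Z$ is again locally constant. If $n=0$, then $Z$ is locally the truncation of $y_0$ to $[-1,1]$. The values at $s=\pm1$ follow from Lemma~\ref{lem:growth}(i).

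(ii) Choose $\delta_1$ small and then $R_0$ large, so that the right side of \eqref{eq:linear} for $n=0$ is at most $E_0/100$ on $J=\{\delta_1\le E_0\le2\delta_1\}$. Since $t_0\to\infty$ with $R_0$, we have $J\subset[2t_0/3,t_0]$. Write $E=E_0(t)$.

Suppose that every centroid $z_{0,j}$ is within $E/4$ of some $z'_{0,l}+w$. The centroids of each ring are well separated, so this matching is a bijection. Averaging over the eight points gives $|c_0-c_0'-w|\le E/4+E/50$. Hence matched points have the same index, and $|x_0-x_0'|\le0.52E$. But \eqref{eq:linear} gives $|x_0-x_0'|\ge0.98E$. So some $z=z_{0,j}$ has distance at least $\delta_1/4$ from all the points $z'_{0,l}+w$. The cores have radius at most $R_0^{-10}$, and we take $\rho=\delta_1/10$.
\end{proof}

\section{Arrays of cascades}\label{sec:arrays}

All parameters of Section~\ref{sec:cascade} are now fixed, with $2t_0/3\ge1$, and constants may depend on them. We place many cascades in one fluid and show that each of them sees the others as a field satisfying \eqref{eq:driven}.

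\subsection{Initial configuration}
For a large constant $D$, neutralize the cascade by a distant negative bump,
\[ \Pi=W-\Gamma\varphi(\cdot-D),\qquad\Pi^{N,s}=W^{N,s}-\Gamma\varphi(\cdot-D),\qquad\Gamma=\int W. \]
An \emph{array} with parameters $A\ge2t_0/3$, $S\in\mathbb N$ and $d>0$ is a square of side $Sd$ divided into $S^2$ squares of side $d$. At the center $p$ of each small square we place the \emph{cell}
\[ A\,\Pi\Big(\frac{\cdot-p}\ell\Big),\qquad\ell=\frac d{D^2A}. \]
A countable family of arrays is \emph{admissible} if the concentric triples of its squares are disjoint subsets of the unit disk and
\begin{equation}\label{eq:admissible}
\sum S^{-1}\le1,\qquad\sum e^AS^2d^2<\infty.
\end{equation}
The sum $\omega_0$ of all its cells then belongs to $\mathcal X$.

Enumerate the cells, with parameters $p_i,A_i,d_i,\ell_i$. We have $|p_i-p_k|\ge\max\{d_i,d_k\}$ for $i\ne k$, and
\begin{equation}\label{eq:packing}
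\sum_i\frac{d_i^3}{(d_i+|p_i-p_k|)^3}\le C\qquad\text{for every }k.
\end{equation}
Indeed, the array containing $p_k$ gives a convergent lattice sum, and any other array gives at most $S^2d^3/(Sd)^3=1/S$.

For $s\in[-1,1]^N$, keep the first $N$ cells and replace $\Pi$ by $\Pi^{N,s_i}$ in cell $i$. Let $\omega^{N,s}$ be the Yudovich solution with this bounded datum, and $u^{N,s}$ its velocity. The data converge to $\omega_0$ in every finite $L^p$, uniformly in $s$. Let $p_i(t)$ be the fluid trajectory starting at $p_i$.

\subsection{Geometry and independent outcomes}

\begin{lemma}\label{lem:geometry}
If $D$ is sufficiently large, independently of the admissible family, then every $\omega^{N,s}$ satisfies the following on $0\le t\le3$.
\begin{enumerate}[label=(\roman*)]
\item The transported cell $i$ lies in $B(p_i(t),d_i/100)$.
\item $|p_i(t)-p_k(t)-(p_i-p_k)|\le CD^{-2}|p_i-p_k|$, with $C$ independent of $D$.
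\item The transported positive part of cell $i$, in the variables $A_it$ and $(z-p_i)/\ell_i$ and divided by $A_i$, is a driven cascade.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume on an initial interval that (i) holds and $|p_i(t)-p_k(t)|\ge|p_i-p_k|/2$. Let $u_i$ be the velocity induced by cell $i$. By \eqref{eq:speed}, $|u_i|\le CA_i\ell_i=CD^{-2}d_i$. The cell has mean zero and $L^1$ norm at most $CD^{-4}d_i^2$. Hence, at distance $\varrho\ge d_i/20$ from $p_i(t)$,
\[ |u_i|+\varrho|\nabla u_i|\le CD^{-4}d_i^3\varrho^{-2}. \]
Let $\chi$ be smooth, equal to zero on $B(0,1/20)$ and to one outside $B(0,1/10)$. Put
\[ U(t,z)=\sum_i\chi\Big(\frac{z-p_i(t)}{d_i}\Big)u_i(t,z). \]
On cell $i$, the full velocity is $u_i+U$. If $p_k(t)$ is the center nearest to $z$, then $|z-p_i(t)|\ge|p_i-p_k|/4$ for every $i$. Thus \eqref{eq:packing} gives $\|\nabla U\|_{L^\infty}\le CD^{-4}$.

Let $z(t)$ and $z'(t)$ be particles in cells $i$ and $k$, where $i=k$ is allowed. Gronwall's inequality gives
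\begin{equation}\label{eq:particles}
|z(t)-z'(t)-(z(0)-z'(0))|\le Ct\big(D^{-4}|z(0)-z'(0)|+D^{-2}(d_i+d_k)\big).
\end{equation}
Cell $i$ starts inside $B(p_i,2d_i/D)$. For large $D$, inequality \eqref{eq:particles} improves both assumptions and proves (i) and (ii).

For (iii) we need the times $t\le2t_0/A_i$, which are at most $3$. At these times, \eqref{eq:particles} bounds relative displacements within cell $i$ by $C\ell_i$. The positive part thus has diameter at most $C\ell_i$, and its distance from the negative part is at least $D\ell_i/2$. In the rescaled variables, the negative part and the other cells have Lipschitz constant at most $CD^{-2}$ on the positive part. This implies \eqref{eq:driven} for large $D$.
\end{proof}

Fix such a $D$. Each cell $i\le N$ now has an outcome $Z_i(s)$. By Yudovich's uniqueness theorem and Lemma~\ref{lem:compact} below, the velocity $u^{N,s}$ and the centroids of all transported pieces depend continuously on $s$. By Proposition~\ref{prop:outcome}(i), so does $Z_i$.

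\begin{lemma}\label{lem:independent}
Let $I\subset\{1,\dots,N\}$ and let $g:[-1,1]^N\to[-1/2,1/2]^I$ be continuous. There exists $s$ with $Z_i(s)=g_i(s)$ for all $i\in I$.
\end{lemma}

\begin{proof}
Put $s_i=0$ for $i\notin I$. For $i\in I$, the continuous function $Z_i-g_i$ is positive on the face $s_i=1$ and negative on the face $s_i=-1$. By the Poincar\'e--Miranda theorem these functions have a common zero.
\end{proof}

\subsection{Counting distinct velocities}
Two solutions may carry the lattice of cells to different places, so a difference of outcomes need not give a difference of velocities. The next proof shows that the possible positions of the lattice are too few to affect the count.

\begin{lemma}\label{lem:count}
There is $c>0$, independent of the admissible family, with the following property. Consider an array $(A,S,d)$ of the family and a time $t\le1$ with $At\in J$. Suppose that $S^2/\log(1/d)$ is sufficiently large, depending on $\omega_0$. For every large $N$, there are at least $e^{S^2/10}$ parameters $s$ such that any two of the corresponding velocities satisfy
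\[ \|u(t)-u'(t)\|_{L^\infty}\ge cd,\qquad\|u(t)-u'(t)\|_{L^2}\ge cSd^2/A. \]
\end{lemma}

\begin{proof}
Put $n=S^2$ and relabel the cells of the array $1,\dots,n$ so that consecutive cells are neighbors. By Lemma~\ref{lem:independent}, for each of the $2^n$ patterns in $\{-1/2,1/2\}^n$ we can choose a solution $\omega^{N,s}$ with these outcomes.

\emph{Positions.}
The displacement $p_1(t)-p_1$ is bounded by a constant depending on $\omega_0$, by \eqref{eq:speed}. By Lemma~\ref{lem:geometry}(ii), the displacements of consecutive cells differ by at most $CD^{-2}d$. Over $\lceil D\rceil$ steps they change by at most $d/100$, provided $D$ was chosen large. Record the displacement of every $\lceil D\rceil$th cell, starting with the first, rounding each coordinate down to a multiple of $d/100$. There are at most $Cd^{-2}$ possibilities for the first entry, and nine for each later entry. Hence at least $2^n/(Cd^{-2}9^{n/D})$ patterns have the same record. Any two of their solutions satisfy $|p_i(t)-p_i'(t)|\le d/20$ for all $i$.

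A Hamming ball of radius $n/4$ contains at most $2^ne^{-n/8}$ patterns, by Hoeffding's inequality. A greedy selection therefore gives
\[ \frac{e^{n/8}}{Cd^{-2}9^{n/D}}\ge e^{n/10} \]
patterns with the same record, any two of which differ in at least $n/4$ cells.

\emph{Separation.}
Let $\omega,\omega'$ be two of the selected solutions, and let $i$ be a cell in which their outcomes differ. Take the disk of Proposition~\ref{prop:outcome}(ii), rescaled to radius $\rho\ell$. Choose a standard cutoff $0\le\chi_i\le1$ equal to one on this disk and supported in its double. Its support lies in $B(p_i(t),d/50)\subset B(p_i'(t),d/10)$. By Lemma~\ref{lem:geometry}, it meets no other cell of either solution, and these supports are disjoint for different $i$.

On the support of $\chi_i$, the function $\omega(t)$ is nonnegative and includes one core of ring $0$. The positive part of $\omega'(t)$ there comes only from the inner rings. Consequently,
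\[ \int\nabla^\perp\chi_i\cdot(u'-u)(t)=\int\chi_i\,(\omega-\omega')(t)\ge2\pi(1-\mu_0)A\ell^2\ge\pi A\ell^2. \]
Since $\|\nabla\chi_i\|_{L^1}\le C\ell$, we get $\|u-u'\|_{L^\infty}\ge cA\ell$. Since $\|\nabla\chi_i\|_{L^2}\le C$, summing over at least $n/4$ cells gives $\|u-u'\|_{L^2}\ge cSA\ell^2$. Finally, $\ell=d/(D^2A)$.
\end{proof}

\section{Limit of solution sequences and proof of the main theorem}\label{sec:limit}

\subsection{Compactness}
The following statement is essentially \cite[Lemma 8.1]{Choi}.

\begin{lemma}\label{lem:compact}
Let $\omega_j$ be solutions whose data belong to $\mathcal X$, are supported in a fixed disk, and converge to $\omega_0$ in every finite $L^p$. A subsequence converges to a solution with datum $\omega_0$, in $C([0,T];L^p)$ for all finite $T$ and $p$. The velocities converge in $C([0,T];L^2\cap L^\infty)$.

If $\nu_j$ is transported by $u_j$, with data supported in a fixed disk and converging in $L^2$, then along this subsequence $\nu_j$ converges in $C([0,T];L^2)$ to the function transported by the limiting velocity.
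\end{lemma}

\begin{proof}
The conserved norms bound $u_j$ in $L^\infty_t(H^1\cap L^\infty)$. In particular, the supports stay in a fixed disk on $[0,T]$. The derivative $\partial_tu_j=-K*\operatorname{div}(u_j\omega_j)$ is bounded in $L^\infty_tL^2$. A subsequence therefore converges in $C_tL^2_{\rm loc}$ to a divergence-free field $u\in L^\infty_t(H^1\cap L^\infty)$.

By the stability theorem of \cite[Section II.3]{DL}, transported functions converge in $C_tL^p$ whenever their data converge in $L^p$. This applies to $\omega_j$ and $\nu_j$. The Biot--Savart operator maps mean-zero $L^4$ functions on a fixed disk boundedly into $L^2\cap L^\infty$. Hence $u=K*\omega$ and the velocities converge as stated.
\end{proof}

\subsection{Choice of the arrays and the entropy bound}
Choose amplitudes $A_1,A_2,\ldots\ge2t_0/3$ such that the intervals $J/A_m$ cover $(0,1]$. Put
\[ S_k=\Big\lceil2^{k/2}+\sqrt{10\,h(2^{-k-1})}\Big\rceil. \]
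Since $h$ is nonincreasing, the hypothesis of Theorem~\ref{thm:main} gives $\sum4^{-k}S_k^2<\infty$. For each $m$ and each $k\ge k_m$, take an array with parameters
\[ A=A_m,\qquad S=S_k,\qquad d=3\cdot2^{-k}/c, \]
where $c$ is the constant of Lemma~\ref{lem:count}. The sums $\sum_kS_k^{-1}$ and $\sum_kS_k^2d^2$ converge. Choosing $k_m$ large, we can therefore arrange \eqref{eq:admissible} and make the total area as small as we wish. Squares of sufficiently small total area can be placed disjointly in the unit disk, by rounding their sides up to powers of two and inserting them in decreasing order. We obtain an admissible family and a datum $\omega_0\in\mathcal X$.

Fix $0<t\le1$ and choose $m$ with $A_mt\in J$. Since $S_k^2\ge2^k$, Lemma~\ref{lem:count} applies to the array $(m,k)$ for all large $k$. For each large $N$ it gives $\lceil e^{S_k^2/10}\rceil$ solutions $\omega^{N,s}$ whose velocities at time $t$ have mutual uniform distance at least $3\cdot2^{-k}$. By Lemma~\ref{lem:compact}, along a common subsequence they converge to solutions with datum $\omega_0$, and the distances persist. For $2^{-k-1}<\eps\le2^{-k}$, no ball of radius $\eps$ contains two of the limiting velocities. Hence
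\[ \mathcal H_t(\eps)\ge S_k^2/10\ge h(2^{-k-1})\ge h(\eps). \]
This proves Theorem~\ref{thm:main}(i).

If $\int\sqrt h<\infty$, then $\sum2^{-k}S_k<\infty$. In this case take $d^2=3\cdot2^{-k}A_m/(cS_k)$. The areas $S_k^2d^2$ are again summable in $k$, and the second inequality of Lemma~\ref{lem:count} gives the same conclusion in $L^2$.

\subsection{Infinite dimension}
Fix $T>0$, and let $\mathcal S\subset C([0,T];L^2)$ be the set of velocities of the solutions with datum $\omega_0$. It is compact by Lemma~\ref{lem:compact}. Given $k$, choose a set $I$ of $k$ cells with $t_0/A_i\le T$. For $u\in\mathcal S$, transport the cores of ring $0$ and the inner part of each of these cells by $u$. Their centroids define a number $y_0$ for each cell by the formula of Section~\ref{sec:cascade}. We obtain a map $y:\mathcal S\to\mathbb R^I$, which is continuous by Lemma~\ref{lem:compact}.

Suppose that $\dim\mathcal S<k$. Then every value of $y$ is unstable~\cite[Theorem VI 1]{HW}. That is, arbitrarily small continuous perturbations of $y$ omit that value. Hence there is a continuous $g:\mathcal S\to[-1/2,1/2]^I$ with $y(u)\ne g(u)$ for all $u\in\mathcal S$. Extend $g$ to $C([0,T];L^2)$ by Tietze's theorem, keeping its range.

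For each large $N$, Lemma~\ref{lem:independent} gives $s$ with $Z_i(s)=g_i(u^{N,s})$ for all $i\in I$. By Proposition~\ref{prop:outcome}(i), each of these outcomes equals the number $y_0$ of its cell. Lemma~\ref{lem:compact} gives a limit $u\in\mathcal S$ with $y(u)=g(u)$, a contradiction. Since $k$ is arbitrary, this completes the proof of Theorem~\ref{thm:main}.

\section{Upper bounds for the number of solutions}\label{sec:upper}

We prove Theorem~\ref{thm:upper}. The flow moves vorticity across only a few dyadic scales, outside a small set. The entropy at resolution $2^{-k}$ is therefore controlled by the part of the datum at nearby scales.

\subsection{Entropy of Sobolev balls and distortion of the flow}
Fix $\omega_0\in\mathcal X$ and $t>0$. The velocities are uniformly bounded, so all functions below are supported in a fixed disk, and only particle labels in a fixed bounded set are involved. Let $\mathcal B$ be a larger disk. Outside $\mathcal B$, the difference of two velocities is antiholomorphic and $O(|z|^{-2})$. By the maximum principle, its $L^\infty(\mathbb R^2)$ and $L^2(\mathbb R^2)$ norms are bounded by a constant times its supremum on $\mathcal B$. It suffices to estimate the entropy in $C(\overline{\mathcal B})$.

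We use two known facts. First, for $s>0$ and $sp>2$, a ball of radius $\alpha$ in $W^{s,p}(\mathcal B)$ has $\eps$-entropy in $C(\overline{\mathcal B})$ at most
\begin{equation}\label{eq:BS}
C(\alpha/\eps)^{2/s},
\end{equation}
see~\cite{BS} and~\cite[Section 3.3]{ET}. Second, if $\mathsf M$ is the maximal operator, then a Sobolev function satisfies
\begin{equation}\label{eq:maximal}
|f(x)-f(y)|\le C|x-y|\big(\mathsf M|\nabla f|(x)+\mathsf M|\nabla f|(y)\big)
\end{equation}
for $x,y$ outside a null set~\cite[Appendix A]{CDL}.

Let $X_{t'}$ be the flow of any solution, and write $X=X_t$. As in~\cite{CDL}, applying \eqref{eq:maximal} to the velocity gives
\begin{equation}\label{eq:distortion}
\Big|\log\frac{|X(x)-X(y)|}{|x-y|}\Big|\le G(x)+G(y),\qquad G(x)=C\int_0^t\mathsf M|\nabla u|(t',X_{t'}(x))\,dt'.
\end{equation}
For every $1<r<\infty$, the norm $\|G\|_{L^r}$ is bounded independently of the solution.

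\subsection{Decomposition of the vorticity}
Fix $0<\gamma<1$ and $2<p\le3$. Let $\mathbb E_j$ be averaging over dyadic squares of side $2^{-j}$. For large $k$ put $L=2\lceil k^{\gamma/2}\rceil$ and split
\[ \omega_0=\mathbb E_{k-L}\omega_0+f_k+(\omega_0-\mathbb E_{k+L}\omega_0),\qquad f_k=(\mathbb E_{k+L}-\mathbb E_{k-L})\omega_0. \]
Let $\mathcal N$ be the set of labels at which $G>L/10$, together with those within $k^{-6}2^{L-k}$ of the dyadic grid of side $2^{L-k}$. Chebyshev's inequality with $r=12/\gamma$ gives $|\mathcal N|\le Ck^{-6}$. By \eqref{eq:distortion}, $X$ changes distances between labels outside $\mathcal N$ by a factor at most $2^{L/3}$.

\emph{The coarse part.}
Put $F=(\mathbb E_{k-L}\omega_0)\circ X^{-1}$. Two labels outside $\mathcal N$ in different squares of side $2^{L-k}$ have images at distance at least $k^{-6}2^{2L/3-k}>2\cdot2^{L/2-k}$. Thus, on each dyadic square of side $2^{L/2-k}$, the function $F$ is constant outside $X(\mathcal N)$. Now $(F-\mathbb E_{k-L/2}F)(x)$ is the average of $F(x)-F(y)$ over $y$ in the square containing $x$. The integrand vanishes unless $x$ or $y$ lies in $X(\mathcal N)$. Jensen's and H\"older's inequalities give
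\[ \|F-\mathbb E_{k-L/2}F\|_{L^3}\le C\|\omega_0\|_{L^6}|\mathcal N|^{1/6}\le C/k. \]
The function $\mathbb E_{k-L/2}F$ lies in a bounded subset of a fixed space of dimension $C4^k2^{-L}$. At resolution comparable to $2^{-k}$, its velocity has entropy at most $Ck4^k2^{-L}$.

\emph{The fine part.}
The value $(\omega_0-\mathbb E_{k+L}\omega_0)(x)$ is the average of $\omega_0(x)-\omega_0(y)$ over the dyadic square of side $2^{-k-L}$ containing $x$. Let $f(x)$ be the part of this average coming from pairs with $x,y\notin\mathcal N$. The rest has $L^3$ norm at most $C/k$, as above.

For the pairs defining $f$, we have $|X(x)-X(y)|\le\varsigma:=2\cdot2^{-k-2L/3}$. Test $f\circ X^{-1}$ against a smooth function $\chi$ and exchange $x$ and $y$ in the term containing $\omega_0(y)$. The integrand becomes $\omega_0(x)\big(\chi(X(x))-\chi(X(y))\big)$. By \eqref{eq:maximal},
\[ \Big|\int(f\circ X^{-1})\chi\Big|\le C\varsigma\|\omega_0\|_{L^8}\|\nabla\chi\|_{L^{8/7}}. \]
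The Calder\'on--Zygmund inequality now bounds the velocity of $f\circ X^{-1}$ by $C\varsigma$ in $L^8$. This velocity is also bounded in $W^{1,8}(\mathcal B)$, and hence by $C\varsigma^{1/2}$ in $W^{1/2,8}(\mathcal B)$. By \eqref{eq:BS}, its entropy at resolution comparable to $2^{-k}$ is at most $C\varsigma^216^k\le C4^k2^{-L}$.

\subsection{Summation over the scales}
The remaining vorticity consists of $f_k\circ X^{-1}$ and the two errors. Its velocity has $W^{1,p}(\mathcal B)$ norm at most $C(\|f_k\|_{L^p}+k^{-1})$. Entropy is subadditive under sums of sets when the resolutions are added. Using \eqref{eq:BS} once more and $k2^{-L}\le k^{-2}$, we conclude that
\begin{equation}\label{eq:upper}
4^{-k}\mathcal H_t(2^{-k})\le C\big(\|f_k\|_{L^p}^2+k^{-2}\big).
\end{equation}
Since $k-L\to\infty$, we have $f_k\to0$ in $L^p$. This proves $\eps^2\mathcal H_t(\eps)\to0$.

The differences $(\mathbb E_j-\mathbb E_{j-1})\omega_0$ are orthogonal in $L^2$, and each occurs in $O(j^{\gamma/2})$ of the functions $f_k$, all with $k\asymp j$. Hence $\sum_kk^{-\gamma/2}\|f_k\|_{L^2}^2<\infty$. Choose $p>2$ with $4/p=2-\gamma/4$. Interpolation with the uniform $L^4$ bound gives
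\[ \|f_k\|_{L^p}^2\le C\|f_k\|_{L^2}^{2-\gamma/2}\le C\big(k^{\gamma/2}\|f_k\|_{L^2}^2+k^{-3/2}\big), \]
where the last step distinguishes whether $\|f_k\|_{L^2}\ge1/k$. By \eqref{eq:upper},
\[ \sum_kk^{-\gamma}4^{-k}\mathcal H_t(2^{-k})<\infty. \]
Since $\mathcal H_t$ is nonincreasing, this is the integral bound for $\gamma<1$, which implies it for larger $\gamma$. Theorem~\ref{thm:upper} is proved.

\end{document}
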